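\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,esint}
\usepackage[margin=3cm]{geometry}
\setenumerate{label={\rm(\alph*)}}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}\newcommand{\A}{\mathbb A}\newcommand{\LL}{\mathbb L}
\newcommand{\Cc}{\mathrm C_c^\infty}\newcommand{\Le}{\mathrm L}
\newcommand{\dd}{\,\mathrm d}\newcommand{\ep}{\varepsilon}\newcommand{\ls}{\lesssim}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sB}{\mathsf B}\newcommand{\sD}{\mathsf D}\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}\newcommand{\sJ}{\mathsf J}\newcommand{\sN}{\mathsf N}
\newcommand{\sR}{\mathsf R}\newcommand{\sY}{\mathsf Y}
\newcommand{\sm}{\mathsf m}\newcommand{\sbb}{\mathsf b}
\newcommand{\cJ}{\mathcal J}\newcommand{\cZ}{\mathcal Z}\newcommand{\HH}{\mathscr H^{n-1}}
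\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\di}{div}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\im}{im}

\begin{document}
\title[Trace Inequalities in Codimension One]{Limiting Trace Inequalities for Vectorial\\ Differential Operators in Codimension One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a homogeneous linear differential operator $\A[D]$ of order $k$ on $\R^n$ satisfies
\[\|D^{k-1}u\|_{\Le^1(\mathrm d\mu)}\le c\|\mu\|_{\Le^{1,n-1}}\|\A[D]u\|_{\Le^1}\]
for all test functions $u$ and all positive measures $\mu$ if and only if it is elliptic and strongly cancelling. This is the endpoint $s=1$ of the trace inequalities of \textsc{Gmeineder, Rai\c t\u a} and \textsc{Van Schaftingen}; already the case of hyperplanes solves a problem posed by them. As a consequence, $\HH(S_u\setminus J_u)=0$ for every function $u$ of bounded deformation. The proof replaces the coarea formula by an estimate for the $\beta$-numbers of positive measures whose spectrum lies near an algebraic cone.
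\end{abstract}
\maketitle

\section{Introduction}
A function with integrable gradient can be restricted to sets of codimension one, however irregular they are. The quantitative form of this fact is the inequality of \textsc{Maz'ya} and \textsc{Meyers--Ziemer} \cite{Maz,MZ},
\begin{equation}\label{eq:MZ}
\int_{\R^n}|u|\dd\mu\le c\|\mu\|_{\Le^{1,n-1}}\|Du\|_{\Le^1},\qquad
\|\mu\|_{\Le^{1,\lambda}}:=\sup_{x,r}r^{-\lambda}|\mu|(B(x,r)).
\end{equation}
Its proof passes to the level sets of $u$ through the coarea formula. This step is unavailable for the symmetric gradient and for most other vectorial operators. Here we determine all operators that can replace the gradient in \eqref{eq:MZ}.

\subsection{Limiting $\Le^1$-estimates}
Let $n\ge2$, let $V,W$ be finite dimensional Euclidean spaces, and let
\begin{equation}\label{eq:form}
\A[D]=\sum_{|\alpha|=k}\A_\alpha\partial^\alpha,\qquad \A[\xi]=\sum_{|\alpha|=k}\xi^\alpha\A_\alpha,\qquad \A_\alpha\in\mathrm{Lin}(V,W),\quad k\geq 1.
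\end{equation}
The operator is \emph{elliptic} if $\A[\xi]$ is injective for all $\xi\in\R^n\setminus\{0\}$, and \emph{cancelling} \cite{VS} if $\bigcap_{\xi\neq0}\im\A[\xi]=\{0\}$. \textsc{Gmeineder, Rai\c t\u a} and \textsc{Van Schaftingen} \cite[Thm.~1.1]{GRV} proved that, for $0\le s<1$ and $q=\frac{n-s}{n-1}$, these two conditions characterise the inequality
\begin{equation}\label{eq:GRV}
\|D^{k-1}u\|_{\Le^q(\mathrm d\mu)}\le c\|\mu\|_{\Le^{1,n-s}}^{1/q}\|\A[D]u\|_{\Le^1}.
\end{equation}
For $s=1$ they showed that $\A[D]$ must in addition be \emph{strongly cancelling}:
\begin{equation}\tag{SC}\label{eq:SC}
\bigcap_{\xi\in H\setminus\{0\}}\im\A[\xi]=\{0\}\quad\text{for every two-dimensional subspace }H\subset\R^n.
\end{equation}
They asked whether this suffices when $\mu$ is the surface measure of a hyperplane \cite[Open Problem~5.3]{GRV}. Traces on hyperplanes are known under $\mathbb C$-ellipticity \cite{BDG,GRV} and under boundary ellipticity \cite{GRV2}. For general measures, the endpoint has been studied in a martingale model by \textsc{Stolyarov} \cite{St}. On $\R^n$ it was, to our knowledge, open even for the symmetric gradient in the plane. Our main result completes the range of \eqref{eq:GRV}.

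\begin{theorem}\label{thm:main}
Let $n\ge2$ and let $\A[D]$ be as in \eqref{eq:form}. The following are equivalent:
\begin{enumerate}
\item $\A[D]$ is elliptic and strongly cancelling.
\item There is $c>0$ such that, for all $u\in\Cc(\R^n,V)$ and all positive Borel measures $\mu$,
\[\|D^{k-1}u\|_{\Le^1(\mathrm d\mu)}\le c\|\mu\|_{\Le^{1,n-1}}\|\A[D]u\|_{\Le^1}.\]
\item For every hyperplane $\Sigma$ there is $c>0$ such that $\|D^{k-1}u\|_{\Le^1(\Sigma;\HH)}\le c\|\A[D]u\|_{\Le^1}$ for all $u\in\Cc(\R^n,V)$.
\end{enumerate}
\end{theorem}

For $k=1$, condition (a) is $\mathbb C$-ellipticity \cite[Thm.~1.4]{GRV}. The theorem therefore covers the symmetric gradient and, for $n\ge3$, its trace-free part. We deduce it from a statement on potentials. By an \emph{odd kernel} we mean an odd function that is smooth on $\R^n\setminus\{0\}$ and homogeneous of degree $1-n$.

\begin{theorem}\label{thm:K}
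Let $\LL[D]$ be a homogeneous constant coefficient operator of order $d\geq1$ on $W$-valued maps, such that $\bigcap_{\xi\in H}\ker\LL[\xi]=\{0\}$ for every two-dimensional subspace $H$. Let $K$ be a $W$-valued odd kernel. Then
\[\int_{\R^n}\Big|\int_{\R^n}K(x-y)\cdot f(y)\dd y\Big|\dd\mu(x)\le c\|\mu\|_{\Le^{1,n-1}}\|f\|_{\Le^1}\]
for all positive Borel measures $\mu$ and all $f\in\Cc(\R^n,W)$ with $\LL[D]f=0$.
\end{theorem}

Oddness cannot be dropped, see \cite{RSS}. The critical fields in Theorem~\ref{thm:K} are close to $w\nu$, with a fixed $w\in W$ and a positive measure $\nu$. The spectrum of $\nu$ then lies near $\{\xi:\LL[\xi]w=0\}$. We call $X\subset\R^n$ an \emph{admissible cone} if it is the common zero set of homogeneous real polynomials of positive degree and contains no two-dimensional subspace. With the infimum taken over affine hyperplanes, set
\[\beta_\nu(x,\ell)^2=\inf_H\frac1{\ell^{n+1}}\int_{B(x,\ell)}\dist(y,H)^2\dd\nu(y),\quad
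J(\ell)=\int\beta_\nu(x,\ell)^2\dd\nu(x),\quad \cJ(\nu)=\int_0^\infty J(\ell)\frac{\mathrm d\ell}\ell .\]

\begin{theorem}\label{thm:beta}
For every admissible cone $X$ there are $c>0$ and a closed cone $Z$ with $Z\cap X=\{0\}$ such that
\[\cJ(\nu)\le c\int_Z\frac{|\widehat\nu(\xi)|^2}{|\xi|}\dd\xi\qquad\text{for all }0\le\nu\in\Cc(\R^n).\]
\end{theorem}

This is in the spirit of \textsc{Chang} and \textsc{Tolsa} \cite{CT}, who control singular integrals by $\Le^2$-norms of projections. Their hypothesis corresponds to $Z$ being a conical neighbourhood of a hyperplane. Likewise, the dimensional estimates of \cite{ADHR,AR} reach dimension $n-1$ when some hyperplane meets $X$ only at the origin. Under \eqref{eq:SC} there need not be such a hyperplane.

\subsection{Consequences for function spaces}
Let $\mathrm{BV}^\A(\R^n)$ consist of those $u\in\mathrm W^{k-1,1}(\R^n,V)$ for which $\A[D]u$ is a finite measure. We write $\mathcal M$ for the Hardy--Littlewood maximal operator, $S_u$ for the set of non-Lebesgue points of $u$, and $J_u$ for its jump set.

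\begin{theorem}\label{thm:BV}
Let $\A[D]$ be elliptic and strongly cancelling, and let $u\in\mathrm{BV}^\A(\R^n)$.
\begin{enumerate}
\item $\int\mathcal M(D^{k-1}u)\dd\mu\le c\|\mu\|_{\Le^{1,n-1}}|\A[D]u|(\R^n)$ for all positive Borel measures $\mu$.
\item If $E$ is a Borel set with $|\A[D]u|(E)=0$, then $\HH(E\cap S_{D^{k-1}u})=0$.
\end{enumerate}
Moreover, $\HH(S_u\setminus J_u)=0$ for every $u\in\mathrm{BD}_{\mathrm{loc}}(\R^n)$.
\end{theorem}

The last assertion is the Federer--Vol'pert theorem for functions of bounded deformation. It was left open by \textsc{Ambrosio, Coscia} and \textsc{Dal Maso} \cite{ACD} and is stated as a conjecture in the survey \cite{DPR}; see \cite{CFI} for the case of $\mathrm{SBD}^p$.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects notation and two known results. Theorem~\ref{thm:beta} is proved in Section~\ref{sec:cone}. There we combine the broad--narrow method of \textsc{Bourgain} and \textsc{Guth} \cite{BG} with an induction on the cone and a monotonicity formula modelled on that for varifolds. Section~\ref{sec:flat} treats fields of almost constant direction. Section~\ref{sec:proof} reduces Theorems~\ref{thm:main} and~\ref{thm:K} to this case, by a version of the flat/convex dichotomy of \textsc{Ayoush, Stolyarov} and \textsc{Wojciechowski} \cite{ASW,St}. Theorem~\ref{thm:BV} is proved in Section~\ref{sec:BV}.

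\section{Preliminaries}\label{sec:prelim}
\subsection{General notation}
We write $B_r=B(0,r)$, and $Q^\delta$ for the open $\delta$-neighbourhood of a set $Q$. For a kernel $h$ we put $h_\ell=\ell^{-n}h(\cdot/\ell)$. Sums over scales $\ell,t$ run over powers of $2$. Integrable functions are identified with measures. We fix a radial $0\le\phi\in\Cc(B_1)$ of integral one that is positive on $\overline{B_{1/2}}$. The Gaussian is $\gamma(x)=(4\pi)^{-n/2}e^{-|x|^2/4}$. The Poisson kernel is $P(x)=c_n(1+|x|^2)^{-(n+1)/2}$, so that $P_\ell*P_\ell=P_{2\ell}$.

\subsection{Results from harmonic analysis}
The first result is the multilinear restriction theorem of \textsc{Bennett, Carbery} and \textsc{Tao}.

\begin{lemma}[{\cite[Thm.~1.16, Lem.~2.2]{BCT}}]\label{lem:BCT}
Let $\Sigma_1,\dots,\Sigma_n$ be compact pieces of smooth hypersurfaces in $\R^n$ whose unit normals, taken at arbitrary points, have determinant bounded away from zero. Let $\ep>0$ and $M\ge1$. If $\spt\widehat{F_i}\subset\Sigma_i^{3/M}$, then on every ball $B$ of radius $M$,
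\[\Big\|\prod_i|F_i|^{1/n}\Big\|_{\Le^{2n/(n-1)}(B)}\le c_\ep M^{\ep-1/2}\prod_i\|F_i\|_2^{1/n}.\]
\end{lemma}

The second combines the $\Le^2$-bound of \textsc{Girela-Sarri\'on} \cite[Thm.~1]{GS} with the weak type estimate of non-homogeneous Calder\'on--Zygmund theory \cite{NTV}, \cite[Ch.~2]{To}.

\begin{lemma}\label{lem:CZ}
Let $K$ be an odd kernel and $K_*\mu(x)=\sup_{\ell>0}|\int_{|x-y|>\ell}K(x-y)\dd\mu(y)|$. Let $\nu$ be a finite positive measure with $\|\nu\|_{\Le^{1,n-1}}\le A$ and $\int_0^\infty\beta_\nu(x,\ell)^2\frac{\mathrm d\ell}\ell\le A$ for $\nu$-a.e.\ $x$. Then $\nu(\{K_*\mu>\Lambda\})\le c(A,K)|\mu|(\R^n)/\Lambda$ for all finite signed measures $\mu$ and all $\Lambda>0$.
\end{lemma}

\section{Measures with Spectrum near a Cone: Proof of Theorem~\ref{thm:beta}}\label{sec:cone}
In this section $0\le\nu\in\Cc(\R^n)$ is nonzero and $X$ is an admissible cone. Constants never depend on $\nu$. They depend on the scale $M\geq1$ only when written $c_M$.

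\subsection{Local quantities}
Let $N=10n$, $\omega(x)=(1+|x|^2)^{-N/2}$ and $\av h_M=(\omega^3)_M*h$. Since $\omega(x)\omega(y)\ls\omega(x+y)$,
\begin{equation}\label{eq:av}
\av{\av h_\ell}_M\approx\av h_M\quad(h\ge0,\ \ell\le M),\qquad |\varphi*h|^2\ls_\varphi\av{|h|^2}_1\quad(\varphi\in\mathscr S).
\end{equation}
Fix an even Schwartz function $\eta\ge0$ with $\eta\ge1$ on $B_1$ and $\spt\widehat\eta\subset B_1$. Define functions on $\R^n$ by
\begin{gather*}
\sE_\ell=\ell(\eta_\ell*\nu)^2,\qquad \sm_\ell=\omega_\ell*\nu,\qquad
\sbb^H_\ell=\ell^{-2}\omega_\ell*\big(\dist(\cdot,H)^2\nu\big),\qquad\sbb_\ell=\min_H\sbb_\ell^H,\\
\sJ_\ell=\ell\,\sm_\ell\sbb_\ell,\qquad \sD_\ell=\ell^3\min_{|e|=1}(\omega^4)_\ell*|\nabla_{e^\perp}\gamma_\ell*\nu|^2 .
\end{gather*}
Here $\nabla_{e^\perp}$ is the part of the gradient orthogonal to $e$. Thus $\sJ_\ell$ measures how far $\nu$ is from lying in a hyperplane, and $\sD_\ell$ how far it is from depending on one variable. Moving the point by $z$ changes $\sm_\ell$ and $\sbb_\ell^H$ by a factor at most $c/\omega(z/\ell)$, and $\sD_\ell$ by a factor at most $c/\omega(z/\ell)^4$. In particular, $\sJ_M\ls\av{\sJ_M}_M$ and $\av{\sE_M}_M\ls M\sm_M^2$.

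An \emph{$X$-filter} is a function $\psi$ with $\widehat\psi\in\Cc(\R^n\setminus X)$. The symbol $\sR_M$ stands for
\[\sR_M=\av{|\psi*\nu|^2}_M\]
with some $X$-filter $\psi$. This filter may change from line to line and depend on all parameters, including $M$, but not on $\nu$ or on the point. By \eqref{eq:av}, finite sums and multiples of such terms are bounded by a single one. Inequalities between these functions are meant pointwise on $\R^n$.

Given $M$, put $\eta^y=\eta((\cdot-y)/M)$ and, for bounded $Q\subset\R^n$,
\[\sN_Q(y)=M^{-n}\int_Q|\widehat{\eta^y\nu}|^2\dd\xi.\]
Note that $M^{1-2n}\|\eta^y\nu\|_1^2=\sE_M(y)$.

\begin{lemma}\label{lem:loc}
If $\widehat\psi\in\Cc$ is supported in $Q$, then $\av{|\psi*\nu|^2}_M\ls_\psi\av{\sN_{Q^{1/M}}}_M$. If $Q\cap X^{2/M}=\emptyset$, then $\av{\sN_Q}_M\le\sR_M$.
\end{lemma}
\begin{proof}
Let $\Pi$ be the Fourier projection onto $Q^{1/M}$. The map $\nu\mapsto M^{-n}\int\eta^y\Pi(\eta^y\nu)\dd y$ is a Fourier multiplier, and its symbol equals $\|\eta\|_2^2$ on $Q$. By \eqref{eq:av} and Cauchy--Schwarz,
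\[\av{|\psi*\nu|^2}_M\ls\Big\langle M^{-n}\int\eta^y|\Pi(\eta^y\nu)|^2\dd y\Big\rangle_M.\]
Now use $(\omega^3)_M(x-z)\eta^y(z)\ls(\omega^3)_M(x-y)$ and Plancherel's theorem. For the second claim, take an $X$-filter with $\widehat\psi=1$ on $Q^{1/M}$. Then $\eta^y\nu$ and $\eta^y(\psi*\nu)$ have the same Fourier transform on $Q$, so $\sN_Q\le\sR_M$, and we average.
\end{proof}

\subsection{Induction on the cone}
Let $p_1,\dots,p_m$ be homogeneous generators of the ideal of real polynomials vanishing on $X$. A finite family $\mathcal F$ of functions $\psi$ with $\widehat\psi\in\Cc$ is \emph{transversal} to $X$ if, for some $c_0>0$,
\begin{equation}\label{eq:transv}
\text{for each unit vector $v$ there is $\psi\in\mathcal F$ with }\max_j|\partial_vp_j|\ge c_0\text{ on }X\cap(\spt\widehat\psi)^{c_0}.
\end{equation}
Given such a family and $M_0\ge1$, we call
\[\sB=\min_{\psi\in\mathcal F}\av{|\psi*\nu|^2}_{M_0}\]
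a \emph{broad function} for $X$. Constants may depend on $\mathcal F$ and $M_0$.

\begin{lemma}\label{lem:broad}
There is $\kappa=\kappa(n)\in(0,1)$ such that every broad function satisfies, for all large $M$,
\[\av\sB_M\ls M^{-\kappa}\av{\sE_1+\sE_M}_M+\sR_M.\]
\end{lemma}
\begin{proof}
\emph{Step 1}. Split each $\psi\in\mathcal F$ into an $X$-filter and finitely many pieces with spectra in balls of small radius $\delta$ centred on $X\cap\spt\widehat\psi$. For fixed $x$ we select pieces $\psi^1,\dots,\psi^n$, with centres $\xi^i$, and generators $p^i$ as follows. Take a unit vector $v$ orthogonal to all $\nabla p^j(\xi^j)$ with $j<i$, and take $\psi$ from \eqref{eq:transv}. Let $\psi^i$ be the piece of $\psi$ that maximises $\av{|\psi^i*\nu|^2}_{M_0}(x)$, and choose $p^i$ with $|\partial_vp^i(\xi^i)|\ge c_0$.

The vectors $\nabla p^i(\xi^i)$ have determinant at least $c_0^n$ in modulus. For small $\delta$, Lemma~\ref{lem:BCT} therefore applies to the hypersurfaces $\{p^i=0\}\cap\overline{B(\xi^i,2\delta)}$. With $F_i=\psi^i*\nu$ we have
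\[\sB(x)\ls\min_i\av{|F_i|^2}_{M_0}(x)+\sR_{M_0}(x).\]
Only finitely many selections occur, so it suffices to estimate this minimum for one of them.

\emph{Step 2}. Since $\nu\ge0$, we have $|F_i|\ls\av{\eta*\nu}_1$ and hence $\av{|F_i|^2}_M\ls\av{\sE_1}_M$. The sampling formula on a sufficiently fine lattice $\Gamma$ gives
\[\av{|F_i|^2}_{M_0}\ls\sum_{z\in\Gamma}\omega^3(z)|F_i(\cdot-z)|^2.\]
After averaging, the terms with $|z|>M^\ep$ contribute at most $cM^{-\ep}\av{\sE_1}_M$. There are $O(M^{n\ep})$ other terms. Taking $\ep=\ep(n)$ small, it suffices to prove that, for $|z_i|\le M$, $h=\min_i|F_i(\cdot-z_i)|$ and $B=B(y,M)$,
\begin{equation}\label{eq:h}
M^{-n}\int_Bh^2\ls M^{-\frac1{n+2}}A+\sR_M(y),\qquad A=\av{\sE_1+\sE_M}_M(y)+\sR_M(y).
\end{equation}

\emph{Step 3}. Write $F_i=F_i'+F_i''$, where $F_i'$ has spectrum in $\spt\widehat{\psi^i}\cap X^{1/M}$ and $F_i''$ is an $X$-filter applied to $\nu$. Then $h\le h'+\sum_i|F_i''(\cdot-z_i)|$, where $h'=\min(h,\min_i|F_i'(\cdot-z_i)|)$. The sum contributes $\sR_M(y)$ to \eqref{eq:h}. We have $\|\eta^yF_i'(\cdot-z_i)\|_2^2\ls M^nA$, so Lemma~\ref{lem:BCT} gives, for any $\ep'>0$,
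\[\|h'\|^2_{\Le^{2n/(n-1)}(B)}\ls M^{n-1+\ep'}A.\]
By positivity, $\|h'\|_{\Le^1(B)}\ls M^n\av{\eta_M*\nu}_M(y)\ls(M^{2n-1}A)^{1/2}$. H\"older's inequality now yields
\[\int_B(h')^2\ls(M^{n-1+\ep'}A)^{\frac n{n+1}}(M^{2n-1}A)^{\frac1{n+1}}\le M^{n-\frac1{n+1}+\ep'}A,\]
which proves \eqref{eq:h}.
\end{proof}

Suppose that non-negative functions $\sF$ and $\sY$ are associated with each $\nu$. We call $X$ \emph{good for} $(\sF,\sY)$ if for every $\ep>0$ there is $M\ge1$ with
\begin{equation}\label{eq:good}
\av\sF_M\le\ep\av\sY_M+\sR_M .
\end{equation}
By \eqref{eq:av}, this inequality persists for all larger $M$, with $c_n\ep$ in place of $\ep$.

\begin{lemma}\label{lem:ind}
Assume that every line through the origin is good for $(\sF,\sY)$. Assume also that every admissible cone is good for $(\sB,\sY)$, for each of its broad functions $\sB$. Then every admissible cone is good for $(\sF,\sY)$.
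\end{lemma}
\begin{proof}
By Hilbert's basis theorem, we may assume that all admissible cones strictly contained in $X$ are good for $(\sF,\sY)$. We may also assume that $X$ is not contained in a line. For $|e|=1$ consider the admissible cone
\[X_e=\{0\}\cup\{\xi\in X:\partial_ep_j(\xi)=0\text{ for all }j\}.\]
If $X_e=X$, the ideal of $X$ is closed under $\partial_e$. Taylor's formula then gives $X+\R e\subset X$, and admissibility forces $X\subset\R e$. Hence $X_e\subsetneq X$.

Given $\ep$, we thus have \eqref{eq:good} with an $X_e$-filter $\psi^e$ and a scale $M_e$. The bound in \eqref{eq:transv} holds for $\psi^e$ and all $v$ near $e$, with some positive constant. By compactness of the sphere, finitely many $\psi^e$ form a transversal family. If $M_0$ is the largest of their scales, then $\av\sF_{M_0}\le c_n\ep\av\sY_{M_0}+c_n\sB$. Average this at a large scale $M$ and use the assumption on $\sB$.
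\end{proof}

\begin{proposition}\label{prop:growth}
Let $0<\ep<1$ and $R\geq 1$. There are $c,R'$ such that, for all $M\ge1$,
\[\int_{B_R}|\widehat\nu|^2\le cM^{1-n+\ep}\|\nu\|_1^2+c_M\int_{B_{R'}\setminus X^{3/M}}|\widehat\nu|^2 .\]
\end{proposition}
\begin{proof}
Take $\sF=\sE_1$ and $\sY=\sum_{t\ge1}t^{\ep/2}\sE_t$. If $X$ is a line, then $|B_2\cap X^{2/M}|\ls M^{1-n}$, and Lemma~\ref{lem:loc} gives $\av{\sE_1}_M\ls\av{\sE_M}_M+\sR_M$. So lines are good. By Lemmas~\ref{lem:broad} and~\ref{lem:ind}, all admissible cones are good.

Put $E_\ell=\int\sE_\ell$, so that $E_\ell\ls\ell^{1-n}\|\nu\|_1^2$. Integrating \eqref{eq:good} and rescaling, we find for each $\delta>0$ an $X$-filter with
\[E_\ell\le\delta\sum_{t\ge1}t^{\ep/2}E_{t\ell}+\ell\|\psi_\ell*\nu\|_2^2\qquad\text{for all }\ell.\]
Multiply by $\ell^\ep$ and sum over $\ell\ge1$. For small $\delta$ we can absorb the first term, and get $E_1\le2\sum_{\ell\ge1}\ell^{1+\ep}\|\psi_\ell*\nu\|_2^2$. The terms with $3\ell\le M\dist(\spt\widehat\psi,X)$ involve only frequencies outside $X^{3/M}$. The others sum to $O(M^{1-n+\ep}\|\nu\|_1^2)$. Finally, $\int_{B_R}|\widehat\nu|^2\ls_RE_1$, because $|\varphi*\nu|\ls\av{\eta*\nu}_1$ for $\varphi\in\mathscr S$.
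\end{proof}

We can now bound broad functions by a quantity that vanishes for flat measures.

\begin{lemma}\label{lem:broad2}
Every broad function satisfies $\av\sB_M\ls M^{-\kappa/3}\sJ_M+\sR_M$ for all large $M$.
\end{lemma}
\begin{proof}
Let $\ep=\kappa/6$. Lemma~\ref{lem:loc} and Proposition~\ref{prop:growth}, applied to $\eta^y\nu$, give $\av{\sE_1}_M\ls M^{1+\ep}\sm_M^2+\sR_M$. So Lemma~\ref{lem:broad} yields $\av\sB_M\ls M^{1+\ep-\kappa}\sm_M^2+\sR_M$. Since a minimum is at most the geometric mean, it remains to show that
\begin{equation}\label{eq:b2}
\av\sB_M\ls M^{1+\ep}\sbb_M^2+\sR_M .
\end{equation}
Fix a point and a hyperplane attaining $\sbb_M$ there. After a translation, it is $H=v^\perp$ with $|v|=1$. Take $\psi$ from \eqref{eq:transv} and let $Q=(\spt\widehat\psi)^{1/M}$. By Lemma~\ref{lem:loc}, $\av\sB_M\ls\av{\sN_Q}_M$.

If $\xi\in Q\cap X^{2/M}$, then some generator satisfies $|p(\xi+jv/M)|\ge(c_0j-c)/M-cj^2/M^2$. Hence there is $j_0$, independent of the large number $M$, such that $\xi+jv/M\notin X^{2/M}$ for $j=j_0$ and $j=j_0+1$.

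Let $a(z)=1-\cos(z\cdot v/M)$. The Fourier transform of $a\eta^y\nu$ is $-\frac12$ times the second difference of $\widehat{\eta^y\nu}$ with step $v/M$. A finite sequence is controlled by its second differences and its last two terms. Therefore, for a fixed $R$,
\[\sN_Q(y)\ls M^{-n}\int_{B_R}|\widehat{a\eta^y\nu}|^2+\sN_{B_R\setminus X^{2/M}}(y).\]
The function $a\eta^y\nu$ is non-negative, with integral $O(M^n\sbb_M^H(y))$. Applying Proposition~\ref{prop:growth} to it, we obtain
\[\sN_Q\ls M^{1+\ep}(\sbb_M^H)^2+c_M\sN_{B_{R''}\setminus X^{2/M}}.\]
Since $\av{(\sbb^H_M)^2}_M\ls(\sbb^H_M)^2$, Lemma~\ref{lem:loc} gives \eqref{eq:b2}.
\end{proof}

\subsection{The case of a line}
We next apply Lemma~\ref{lem:ind} with $\sF=\sD_1$. The base case needs three lemmas. We write $z=(z',z_n)$.

\begin{lemma}\label{lem:tang}
Let $H=\{z_n=0\}$, let $x\in H$, and let $\tau\in H$ be a unit vector. Let $\Phi=\Phi^0*\gamma$ be even in $z_n$, with $\Phi^0\in\mathscr S$. Then
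\[\ell^3|\partial_\tau\Phi_\ell*\nu(x)|^2\le\|\Phi^0\|^2\big(\sD_\ell(x)+\ell\,\sm_\ell(x)\sbb^H_\ell(x)\big),\]
where $\|\cdot\|$ is a fixed continuous seminorm on $\mathscr S$.
\end{lemma}
\begin{proof}
Let $\ell=1$ and let $e$ attain $\sD_1(x)$. Two kinds of kernels, when convolved with $\nu$ at $x$, obey the desired bound. The first are the kernels $\partial_v(\Psi^0*\gamma)$ with $v\perp e$ and $\Psi^0\in\mathscr S$. The second are Schwartz functions vanishing on $H$, by Cauchy--Schwarz.

If $|e\cdot e_n|\ge\frac12$, write $\tau=v+ce_n$ with $v\perp e$ and $|c|\le2$, and note that $\partial_n\Phi$ vanishes on $H$. Otherwise, take a unit vector $v\perp e$ with $v_n\ge\frac12$. The function $\Psi=z_n\partial_\tau\Phi$ has the form $\Psi^0*\gamma$, and $\partial_v\Psi-v_n\partial_\tau\Phi$ vanishes on $H$.
\end{proof}

\begin{lemma}\label{lem:linear}
If $X$ is a line, then $\av{\sD_1}_M\ls M^{-2}\av{\sD_{1/2}+\sD_M+\sJ_M}_M+c_M\sbb_M^2+\sR_M$.
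\end{lemma}
\begin{proof}
Fix a point $x_0$, and choose coordinates in which $H=\{z_n=0\}$ attains $\sbb_M(x_0)$. Put $\mathsf w=(\omega^3)_M(\cdot-x_0)$. Call a function \emph{negligible} if it is bounded by $c_M\sbb_M(x_0)/\omega((\cdot-x_0)/M)$. The integral of its square against $\mathsf w$, over $\R^n$ or over $H$, is then at most $c_M\sbb_M(x_0)^2$.

\emph{Step 1. Reduction to $H$.} Let $U=\gamma*\nu$ and $\varphi=\gamma(\cdot,0)$. For $j=0,1$ put
\[U_j(z')=\int\varphi(z'-y')\,y_n^je^{-y_n^2/4}\dd\nu(y),\qquad q(z)=\int e^{-|z-y|}y_n^2\dd\nu(y).\]
The function $q$ is negligible. Expand the Gaussian and its derivatives in $y_n$ for $|y_n|\le1$, and estimate them directly for $|y_n|>1$. This gives, for $a\in\R^{n-1}$ with $|a|\le1$,
\[(\nabla'+a\partial_n)U(z)=e^{-z_n^2/4}\Big[\nabla U_0+\frac{z_n}2(\nabla U_1-aU_0)+\Big(\frac12-\frac{z_n^2}4\Big)aU_1\Big](z')+O(q(z)).\]
Given $x$, take $a=\nabla U_1(x')/U_0(x')$ if this vector has length at most $1$, and $a=0$ otherwise. By Cauchy--Schwarz, $|U_1|^2+|\nabla U_1|^2\ls U_0\,q(\cdot,0)$. In both cases it follows that
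\[|\nabla U_1-aU_0|+|a||U_1|+|a||\nabla U_1|\ls q(x',0)\qquad\text{at }x'.\]
Let $G=|\nabla U_0|+|\nabla^2U_1|$. Taylor's formula around $x'$ gives
\[|(\nabla'+a\partial_n)U(z)|\ls q(z)+e^{-|z_n|}(1+|z-x|)^2\Big(q(x',0)+\int_0^1G(x'+t(z'-x'))\dd t\Big).\]
The derivatives on the left span a hyperplane of directions, which we use as a competitor in $\sD_1(x)$. Square the estimate and integrate against $\omega^4(z-x)\mathsf w(x)$. For $p=(x'+t(z'-x'),0)$ we have $\mathsf w(x)\ls\mathsf w(p)\,\omega^{-3}(z-x)\,\omega^{-3}(z_ne_n)$. Hence
\begin{equation}\label{eq:toH}
\av{\sD_1}_M(x_0)\ls c_M\sbb_M(x_0)^2+\int_HG^2\,\mathsf w\dd\HH .
\end{equation}

\emph{Step 2. Splitting the frequencies.} Let $\vartheta\in\Cc(\{|\xi'|<2\})$ equal $1$ for $|\xi'|\le1$, and let $R=R(M)$ be large. The multipliers $\vartheta(M\xi')$, $\vartheta(\xi'/R)-\vartheta(M\xi')$ and $1-\vartheta(\xi'/R)$ split $\varphi$, and hence $U_0$ and $U_1$, into low, middle and high parts. In any part, we may replace $y_n^je^{-y_n^2/4}$ by a Schwartz function with the same value and derivative at $0$. The resulting error is negligible.

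For the middle parts, consider two cases. If $X\subset\{|\xi_n|\ge|\xi'|\}$, choose replacements with spectrum in $[-\frac1{2M},\frac1{2M}]$. Otherwise, choose replacements with spectrum in $[3R,4R]$. The resulting kernels are bounded in $\mathscr S$, and their spectra lie in a compact subset of $\R^n\setminus X$, uniformly in $H$. So the middle parts of $G^2$ are bounded by $\sR_1$, up to negligible errors. They contribute $\sR_M(x_0)$ to \eqref{eq:toH}.

In the low part of $U_0$, use the replacement $\zeta(y_n/M)$, where $\zeta$ is even, $\zeta(0)=1$ and $\widehat\zeta\in\Cc$. This produces $M\Phi_M*\nu$, with $\Phi$ as in Lemma~\ref{lem:tang} and $\|\Phi^0\|\ls1$. By Cauchy--Schwarz, the low part of $\nabla^2U_1$ is $O((\sm_M\sbb_M^H)^{1/2})$. So the low parts of $G^2$ are $O(M^{-1}\sD_M+\sm_M\sbb^H_M)$, up to negligible errors. They contribute $O(M^{-2}\av{\sD_M+\sJ_M}_M(x_0))$.

For the high part of $U_0$, apply Lemma~\ref{lem:tang} with $\ell=\frac12$; here $\|\Phi^0\|\to0$ as $R\to\infty$. Treating $U_1$ by Cauchy--Schwarz, we see that the high parts of $G^2$ are $o(1)(\sD_{1/2}+\sm_{1/2}\sbb^H_{1/2})$. They contribute $o(1)\big(\av{\sD_{1/2}}_M+c_M\sJ_M\big)(x_0)$. It remains to take $R$ large.
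\end{proof}

\begin{lemma}\label{lem:soft}
Let $X$ be a line, $M\ge1$ and $\delta>0$. There is a finitely supported probability measure $\pi$ such that
\[\av{\sD_1}_M\le\delta\sm_M^2+\delta\,\pi*(\sD_1+\sJ_1)+\sR_M.\]
\end{lemma}
\begin{proof}
Let $X=\R e_n$. Choose a finite set $\Theta=-\Theta\subset e_n^\perp$ on which no nonzero polynomial on $e_n^\perp$ of degree at most $N$ vanishes identically. Let $\pi_i$ give weights proportional to $j^{-2}$ to the points $2^j\theta$, for $1\le j\le i$ and $\theta\in\Theta$. Let $\psi^i$ be filters with $\widehat{\psi^i}=i$ on compact sets exhausting $\R^n\setminus X$.

If the claim fails, then for each $i$ it fails at the origin for $\pi_i$, $\psi^i$ and some $\nu_i$ with $\sm_M(0)=1$. The left-hand side is then bounded. A subsequence of $(\nu_i)$ converges weakly* to a measure $\nu\geq0$ with $\int\omega\dd\nu<\infty$ and $\spt\widehat\nu\subset X$. By dominated convergence and lower semicontinuity, the limit satisfies
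\begin{equation}\label{eq:limit}
\av{\sD_1}_M(0)\ge\delta,\qquad(\sD_1+\sJ_1)(2^j\theta)\ls j^2\quad(j\ge1,\ \theta\in\Theta).
\end{equation}
Both $\nu$ and $U=\gamma*\nu$ are polynomials in $z'$, of some degree $p\le N$. By \eqref{eq:limit}, $p\ne0$, and so $p\ge2$ by positivity. Choose $\theta\in\Theta$ at which the homogeneous part of $U$ of degree $p$ is a nonzero function $g(z_n)$. This function has polynomial growth. As $R=2^j\to\infty$, locally uniformly in $z$,
\[\partial_\theta U(R\theta+z)=R^{p-1}(pg(z_n)+o(1)),\qquad\partial_nU(R\theta+z)=R^p(g'(z_n)+o(1)).\]
If $g$ is not constant, then $g$ and $g'$ are linearly independent. Every hyperplane $e^\perp$ contains a unit vector in the span of $\theta$ and $e_n$, so $\sD_1(R\theta)\gtrsim R^{2p-2}$. If $g$ is constant, then $R^{-p}\nu(R\theta+\cdot)$ tends to a positive multiple of Lebesgue measure, so $\sJ_1(R\theta)\gtrsim R^{2p}$. Both cases contradict \eqref{eq:limit}.
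\end{proof}

\begin{proposition}\label{prop:D}
Every admissible cone is good for $(\sD_1,\sY)$, where
\[\sY=\sD_{1/2}+\sum_{t\ge1}t^{-\kappa/4}(\sD_t+\sJ_t).\]
\end{proposition}
\begin{proof}
Let $X$ be a line and $M$ a power of $2$. We have $\min(c_M\sbb_M^2,\delta\sm_M^2)\le(c_M\delta)^{1/2}\sJ_M$. Hence Lemmas~\ref{lem:linear} and~\ref{lem:soft}, with $\delta=\delta(M)$ small, give
\[\av{\sD_1}_M\ls M^{-1}\big(\av\sY_M+\pi*\sY\big)+\sR_M.\]
Averaging at a scale larger than $M$ and than the support of $\pi$ shows that $X$ is good. Lemma~\ref{lem:broad2} provides the other assumption of Lemma~\ref{lem:ind}.
\end{proof}

\subsection{A monotonicity formula}
Write $D(\ell)=\int\sD_\ell\dd x$. Then $D(\ell)=O(\min(\ell^3,\ell^{1-n}))$ for fixed $\nu$.

\begin{lemma}\label{lem:mono}
We have $\cJ(\nu)\ls\int_0^\infty D(\ell)\frac{\mathrm d\ell}\ell$.
\end{lemma}
\begin{proof}
The function $E(t)=t^{1/2}\|\gamma_{\sqrt t}*\nu\|_2^2$ tends to zero at $0$ and at $\infty$. So it suffices to prove $tE'(t)\ge cJ(\ell)-CD(\ell)$ for $t=2\ell^2$. By scaling, let $\ell=1$. With $U=\gamma_{\sqrt2}*\nu$, the heat equation gives
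\[E'(2)=\sqrt2\int\Big(\frac{U^2}4-2|\nabla U|^2\Big).\]
The matrix $\mathsf C(x)=\frac14\mathrm{Id}+\nabla^2\log U(x)$ is $\frac1{16}$ of the covariance matrix of the probability measure $\gamma_{\sqrt2}(x-\cdot)\nu/U(x)$. Its least eigenvalue $\lambda\ge0$ therefore satisfies $\int U^2\lambda\gtrsim J(1)$.

Let $S=\omega^4*(\nabla\gamma*\nu\otimes\nabla\gamma*\nu)$ and let $e(x)$ be a unit eigenvector for its largest eigenvalue. Then $\sD_1=\tr S-Se\cdot e$. Since $U=\gamma*\gamma*\nu$ and $|\nabla\omega|\ls\omega$,
\[|\nabla U|^2+|\nabla^2U|^2+|\nabla S|\ls\tr S,\qquad|\nabla_{e^\perp}U|^2\ls\sD_1 .\]
Where $\sD_1<\frac12\tr S$, the largest eigenvalue is simple and $e$ is locally smooth. By Cauchy--Schwarz, $|(\partial_jS)e\cdot v|^2\ls\sD_1\tr S$ for unit vectors $v\perp e$. Hence $|\nabla e|^2\ls\sD_1/\tr S$ there.

For small $\delta>0$ let $\chi=\chi_1(\tr S/(\delta U^2))\,\chi_2(\sD_1/\tr S)$. Here $\chi_1$ increases from $0$ to $1$ on $[1,2]$, and $\chi_2$ decreases from $1$ to $0$ on $[\frac18,\frac14]$. Then $|\nabla\chi|\ls1$, uniformly in $\delta$. Put $\Pi=\chi\,e\otimes e$. Integrating $\Pi:\nabla^2(U^2)$ by parts, we get
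\begin{gather*}
\int\Big(\frac{U^2}4-2|\nabla U|^2\Big)=\int I+\frac12\int\nabla(U^2)\cdot\di\Pi,\\
I=\chi U^2\,\mathsf Ce\cdot e-2\chi|\nabla_{e^\perp}U|^2+(1-\chi)\Big(\frac{U^2}4-2|\nabla U|^2\Big).
\end{gather*}
On $A=\{\tr S\le2\delta U^2\}$ we have $\mathsf C=\frac14\mathrm{Id}+O(\sqrt\delta)$ and $I\ge U^2/5$. On $\{\chi<1\}\setminus A$ we have $U^2+\tr S\le c_\delta\sD_1$. Consequently,
\[I\ge\tfrac1{10}U^2(\lambda+\mathbf 1_A)-c_\delta\sD_1\qquad\text{on }\R^n.\]

For the remaining term, let $Y=e\di e-\partial_ee$. Then $\di Y=(\di e)^2-\tr((\nabla e)^2)$ and $\di\Pi=e\,\partial_e\chi+\chi Y+2\chi\,\partial_ee$. We integrate the term containing $Y$ by parts, and use $\partial_ee\perp e$. This gives
\[\Big|\int\nabla(U^2)\cdot\di\Pi\Big|\ls\int U|\nabla U||\nabla\chi|+U^2|\nabla\chi||\nabla e|+\chi U^2|\nabla e|^2+\chi U|\nabla_{e^\perp}U||\nabla e|.\]
On $\spt\chi$ we have $U^2|\nabla e|^2\ls\sD_1/\delta$. So the right-hand side is at most $c\sqrt\delta\int_AU^2+c_\delta D(1)$. Choosing $\delta$ small completes the proof.
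\end{proof}

\begin{lemma}\label{lem:tails}
We have $\int\sJ_1\dd x\ls\sum_{t\ge1}t^{-1}(J(2t)+D(t))$.
\end{lemma}
\begin{proof}
Fix $x$. For dyadic $t\ge1$ let $a_t=\nu(B(x,t))$ and $\epsilon_t=t^{n+1}\beta_\nu(x,t)^2$. Let $A_t$ be an affine function with $|\nabla A_t|=1$ and $\int_{B(x,t)}A_t^2\dd\nu=\epsilon_t$. Choose a dyadic $T\geq 1$ that maximises $T^{-N/2}a_T$. Then $\sm_1(x)\ls T^{-N/2}a_T$. There is $c_0>0$ for which one of the following holds:
\begin{enumerate}
\item $\sD_T(x)\ge c_0T^{1-2n}a_T^2$;
\item $\int_{B(x,T)}\dist(y,L)^2\dd\nu\ge c_0T^2a_T$ for every affine subspace $L$ of codimension two.
\end{enumerate}
Otherwise, normalise $x=0$ and $T=a_T=1$, and pass to a weak* limit as $c_0\to0$. This is possible since $a_t\le t^{N/2}$. The limit is invariant under the translations of a hyperplane, so it charges neither spheres nor subspaces of codimension two. Yet its restriction to $B_1$ has mass one and lies in such a subspace, a contradiction.

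In case (a), $\sJ_1(x)\ls T^{-N}a_T^2\ls T^{-1}\sD_T(x)$.

In case (b), let $t>T$ and choose the sign of $A_t$ so that its gradient makes an angle $\alpha\le\frac\pi2$ with that of $A_T$. Note that $\int_{B(x,T)}(A_T^2+A_t^2)\dd\nu\le2\epsilon_t$. Taking $L=\{A_T=A_t=0\}$ in (b), we get $\alpha^2T^2a_T\ls\epsilon_t$. Also, $|A_T-A_t|^2\ls\epsilon_t/a_T$ at some point of $B(x,T)$. Thus $|A_T-A_t|^2\ls(t/T)^2\epsilon_t/a_T$ on $B(x,t)$, and
\[\int_{B(x,t)}A_T^2\dd\nu\ls(t/T)^{2+N/2}\epsilon_t.\]
Using the hyperplane $\{A_T=0\}$ in $\sbb_1(x)$, we obtain $\sJ_1(x)\ls\sum_{t\geq1}t^{2-N/2}a_t\epsilon_t$. Finally, $\int a_t\epsilon_t\dd x\ls t^{2n+1}J(2t)$ and $N=10n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:beta}]
Let $\mathcal D=\int_0^\infty D(\ell)\frac{\mathrm d\ell}\ell<\infty$. By scaling and Lemmas~\ref{lem:mono} and~\ref{lem:tails},
\[\cJ(\nu)+\int_0^\infty\!\!\int\sJ_\ell\dd x\frac{\mathrm d\ell}\ell\ls\mathcal D.\]
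Integrate the inequality of Proposition~\ref{prop:D} over $\R^n$, rescale it to scale $\ell$, and integrate against $\mathrm d\ell/\ell$. For each $\ep>0$ this gives an $X$-filter with $\mathcal D\le c\ep\mathcal D+\int_0^\infty\|\psi_\ell*\nu\|_2^2\dd\ell$. Take $\ep$ small and let $Z$ be the cone generated by $\spt\widehat\psi$.
\end{proof}

\section{Fields of Almost Constant Direction}\label{sec:flat}
Let $\LL[D]$ and $K$ be as in Theorem~\ref{thm:K}. Let $\mu\in\Cc(\R^n)$ be real-valued with $\|\mu\|_{\Le^{1,n-1}}\le1$. Put $\sigma=\sigma^0=K*\mu$ and $\sigma^\ell=\phi_\ell*\sigma$. The growth of $\mu$ and the usual kernel bounds give
\begin{equation}\label{eq:sigma}
\ell|\nabla\sigma^\ell|+\ell|\partial_\ell\sigma^\ell|+\Big|\sigma^\ell(x)-\int_{|x-y|>\ell}K(x-y)\dd\mu(y)\Big|\le c(K).
\end{equation}

\begin{proposition}\label{prop:core}
For every $\ep>0$ there are $\Lambda_0$ and $c_\ep$, independent of $\mu$, with the following property. Let $B=B(z,R)$, let $\rho\colon\R^n\to[0,R]$ be $1$-Lipschitz, and let $F,G\in\Le^1(B)$ satisfy $\LL[D](F+\di G)=0$ in $B$. Let $E$ be the set of $y\in B(z,R/2)$ such that $|\sigma^\ell(y)-\sigma^R(y)|>\Lambda_0$ for some positive $\ell\in[\rho(y),R]$. Then
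\[\int_E|F|\le\ep\int_B|F|+c_\ep\Big(\int_B|F|-\Big|\int_BF\Big|+\int_B\frac{|G|}\rho\Big).\]
\end{proposition}
\begin{proof}
By scaling and monotone convergence, we may assume that $B=B_2$, $\int_B|F|=1$ and $\inf\rho>0$. It suffices to find, for each unit vector $w\in W$, numbers $\delta$ and $\Lambda_0$ such that
\begin{equation}\label{eq:red}
\int_B\big|F-w|F|\big|\le\delta\quad\text{and}\quad\int_B\frac{|G|}\rho\le\delta\qquad\text{imply}\qquad\int_E|F|\le4\ep .
\end{equation}
Indeed, the sphere of $W$ is compact, and the direction $w$ of $\int F$ satisfies $\int|F-w|F||\le(2-2|\int F|)^{1/2}$. If the bracket in the proposition is not small, the claim is trivial.

Fix $w$. The cone $X=\{\xi:\LL[\xi]w=0\}$ is admissible. By Theorem~\ref{thm:beta}, there is an $X$-filter with
\begin{equation}\label{eq:JZ}
\cJ(h)\le\sum_\ell\ell\|\psi_\ell*h\|_2^2\qquad\text{for all }0\le h\in\Cc(\R^n).
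\end{equation}
Define $\Psi$ by $\widehat\Psi(\xi)=\widehat\psi(\xi)|\LL[\xi]w|^{-2}(\LL[\xi]w)^*\LL[\xi]$. Then $\Psi w=\psi$, and $\|\Psi_\ell*h\|_2\ls\|\psi_\ell*h\|_2$ for scalar $h$. Moreover, $\Psi_\ell*\,\cdot\,=\ell^d\,\Xi_\ell*\LL[D]\,\cdot\,$ for some $X$-filter $\Xi$.

Let $\theta\in\Cc(B_2,[0,1])$ equal $1$ on $B_1$. Put $\nu=\theta|F|$ and $g=\theta F-w\nu$, so that $|g|\le2\nu$ and $\|g\|_1\le\delta$. We may assume $\|\nu\|_1\ge\ep$. We shall choose $c_0$ small, a power of two $L$ large, $\tau$ small, $\lambda$ large, $\delta$ small and $\Lambda_0$ large, in this order. Implicit constants are independent of these parameters, whereas $c'$ may depend on $c_0$, $L$ and $\tau$.

\emph{Step 1. Regularisation.} Define
\begin{align*}
r_1(x)&=\max\big(\tau\rho(x),\ \sup\{\ell-\tau|x-y|:P_\ell*|g|(y)\ge c_0P_\ell*\nu(y)\}\big),\\
r(x)&=\max\big(r_1(x),\ \sup\{\ell-\tau|x-y|:\ell\ge r_1(y),\ \nu(\overline{B(y,\ell)})\ge\lambda\ell^{n-1}\}\big).
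\end{align*}
For small $\delta$, only $\ell\le1$ occurs. Thus $r$ is $\tau$-Lipschitz and $\tau\rho\le r\le1$. If $r_1(x)>\tau\rho(x)$, then $P_\ell*|g|(x)\gtrsim c_0\tau^{2n+2}P_\ell*\nu(x)$ for some $\ell$. The weak type estimate for the centred maximal operator with respect to $\nu$ therefore gives
\begin{equation}\label{eq:pol}
\nu(\{r_1>\tau\rho\})\le c'\delta .
\end{equation}

Let $\zeta$ decrease from $1$ to $0$ on $[1,\frac32]$. For dyadic $t$ put $\zeta^t=\phi_t*\zeta(r/t)$ and $\chi^t=\zeta^t-\zeta^{t/2}$. The $\chi^t$ form a finite non-negative partition of unity with $\spt\chi^t\subset\{t/4\le r\le2t\}$. For $\alpha\neq0$, the derivatives $\partial^\alpha\zeta^t$ and $\partial^\alpha\chi^t$ are $O(\tau t^{-|\alpha|})$ and are supported where $r\approx t$. Set
\[\tilde h=\sum_t\phi_t*(\chi^th),\qquad b_t=t^{1/2}\|\phi_t*(\chi^t\nu)\|_2,\qquad\cZ=\sum_\ell\ell\|\psi_\ell*\tilde\nu\|_2^2<\infty.\]
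Since $\nu(B(x,\ell))\le\lambda\ell^{n-1}$ for $\ell>r(x)$, we have
\begin{equation}\label{eq:dens}
r\tilde\nu\ls\lambda,\qquad\|\tilde\nu\|_{\Le^{1,n-1}}\ls\lambda,\qquad\ell P_\ell*\tilde\nu\ls\lambda\quad\text{for all }\ell>0.
\end{equation}
A translate of $\phi_t$ has second moment $\gtrsim t^2$ about every hyperplane. So $\beta_{\tilde\nu}(\cdot,\ell)^2\gtrsim t\,\phi_t*(\chi^t\nu)$ for $4t\le\ell\le8t$. With \eqref{eq:JZ}, this yields
\begin{equation}\label{eq:bd}
\int r\tilde\nu^2\dd x\ls\sum_tb_t^2\ls\cJ(\tilde\nu)\le\cZ .
\end{equation}
We estimate $\cZ$ by means of $\psi_\ell*\tilde\nu=\Psi_\ell*\widetilde{\theta F}-\Psi_\ell*\tilde g$.

\emph{Step 2. The term $\tilde g$.} Let $\nu^\ell=P_\ell*\tilde\nu$ and $\Gamma^\ell=P_\ell*\tilde g/\nu^\ell$, and put
\[v_\ell(x)=\int P_\ell(x-z)\nu^\ell(z)|\Gamma^\ell(z)-\Gamma^{2\ell}(x)|^2\dd z.\]
Then $\int v_\ell=\int\nu^\ell|\Gamma^\ell|^2-\int\nu^{2\ell}|\Gamma^{2\ell}|^2$, and so $\sum_\ell\int v_\ell\le\int|\tilde g|^2/\tilde\nu\le2\delta$. We can write $\Psi=\Psi'*P$ with $\Psi'\in\mathscr S$. Cauchy--Schwarz and \eqref{eq:dens} then give
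\begin{equation}\label{eq:var}
\ell|\Psi_\ell*\tilde g-(\Psi_\ell*\tilde\nu)\Gamma^{2\ell}|^2\ls\lambda v_\ell .
\end{equation}

If $2\ell>r(y)$, the regularisation changes $P_{2\ell}*\nu(y)$ and $P_{2\ell}*|g|(y)$ by bounded factors only. Hence $|\Gamma^{2\ell}(y)|\le c_1$ for some $c_1\approx c_0$. So the set $Y_\ell=\{|\Gamma^{2\ell}|>c_1\}$ lies in $\{r\ge2\ell\}$. By the maximal inequality, $\tilde\nu(\bigcup_\ell Y_\ell)\ls\delta/c_1$. With \eqref{eq:dens}, we obtain
\begin{equation}\label{eq:Y}
\sum_\ell\ell\big\||\Psi_\ell|*(\mathbf 1_{Y_\ell}\tilde\nu)\big\|_2^2\ls\int_{\bigcup Y_\ell}r\tilde\nu^2\ls\lambda\delta/c_1 .
\end{equation}

Where $|\Gamma^{2\ell}(x)|\le2c_1$, we use \eqref{eq:var}. If $|\Gamma^{2\ell}(x)|>2c_1$ and $y\notin Y_\ell$, Jensen's inequality gives
\[c_1^2\le|\Gamma^{2\ell}(y)-\Gamma^{2\ell}(x)|^2\ls(1+|x-y|/\ell)^{2n+2}\,v_\ell(x)/\nu^{2\ell}(x).\]
Integrating against $|\Psi_\ell(x-y)|\tilde\nu(y)$, we find $|\Psi_\ell|*(\mathbf 1_{Y_\ell^c}\tilde\nu)(x)\ls c_1^{-2}v_\ell(x)$. This quantity is also $O(\lambda/\ell)$, and $|\tilde g|\le2\tilde\nu$. Together with \eqref{eq:Y}, we arrive at
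\begin{equation}\label{eq:g}
\sum_\ell\ell\|\Psi_\ell*\tilde g\|_2^2\ls c_0^2\cZ+c'\lambda\delta .
\end{equation}

\emph{Step 3. The term $\widetilde{\theta F}$.} Let $\ell_0=\lambda^{-1/n}$. We claim that, for $\ell<\ell_0$, we can write $\Psi_\ell*\widetilde{\theta F}=a_\ell+e_\ell$ with
\begin{equation}\label{eq:F}
\sum_{\ell<\ell_0}\ell\|a_\ell\|_2^2\ls(L^{-1}+\tau^2L^{2d+4})\sum_tb_t^2,\qquad\sum_{\ell<\ell_0}\|e_\ell\|_1\le c'(\ell_0+\delta).
\end{equation}
Decompose
\[\Psi_\ell*\widetilde{\theta F}=\sum_{t\le\ell/L}(\Psi_\ell*\phi_t-\Psi_\ell)*(\chi^t\theta F)+\Psi_\ell*(\zeta^{\ell/L}\theta F)+\sum_{t>\ell/L}\phi_t*\Psi_\ell*(\chi^t\theta F).\]
The kernels in the first sum are $O(\frac t\ell P_\ell*\phi_t)$. So its terms have $\Le^2$-norm $O(\ell^{-1/2}(t/\ell)^{1/2}b_t)$. We put them into $a_\ell$; by Young's inequality for sequences, they account for $L^{-1}$ in \eqref{eq:F}.

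For the other terms, let $\chi=\zeta^t$ if $t=\ell/L$, and $\chi=\chi^t$ if $t>\ell/L$. The Leibniz rule and $\LL[D]F=-\LL[D]\di G$ give
\[\Psi_\ell*(\chi\theta F)=\sum_{1\le|\alpha|\le d}\ell^{|\alpha|}\,\Xi^\alpha_\ell*\big(\partial^\alpha(\chi\theta)F\big)+\sum_{|\alpha|\le d+1}\ell^{|\alpha|-1}\,\widetilde\Xi^\alpha_\ell*\big(\partial^\alpha(\chi\theta)G\big),\]
with fixed $X$-filters $\Xi^\alpha$ and $\widetilde\Xi^\alpha$. All their moments vanish. So the rescaled filters, convolved with $\phi_t$ when $t>\ell/L$, are $O(\min(1,\ell/t)^2P_{\max(\ell,t)})$. There are three kinds of terms.

The terms containing $\theta(\partial^\alpha\chi)F$ go into $a_\ell$. Their $\Le^2$-norms are at most
\[c\,\ell^{-1/2}\tau L^{d+1}\min(1,\ell/t)^2\sum_{t'\approx t}b_{t'},\]
and Young's inequality gives the second contribution to \eqref{eq:F}. The terms with $F$ in which a derivative falls on $\theta$ go into $e_\ell$. For each $\ell$, their total $\Le^1$-norm is at most $c'\ell$. The terms with $G$ also go into $e_\ell$. Each has $\Le^1$-norm at most $c'\ell^{-1}\min(1,\ell/t)^2\int_{\spt\chi}|G|$. Summing over $\ell$ and $t$ gives at most $c'\int|G|/r\le c'\delta$. This proves \eqref{eq:F}.

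\emph{Step 4. The set of high density.} The scales $\ell\ge\ell_0$ contribute $O(\ell_0^{1-n})$ to $\cZ$. For the others, \eqref{eq:dens} gives $\ell|\psi_\ell*\tilde\nu|\ls\lambda$, and hence
\[\ell|\psi_\ell*\tilde\nu|^2\ls\ell|a_\ell|^2+\ell|\Psi_\ell*\tilde g|^2+\lambda|e_\ell|.\]
By \eqref{eq:bd}, \eqref{eq:g} and \eqref{eq:F},
\[\cZ\ls(c_0^2+L^{-1}+\tau^2L^{2d+4})\cZ+\ell_0^{1-n}+c'\lambda(\ell_0+\delta).\]
Fix $c_0$, $L$ and $\tau$ so that the first term can be absorbed, and require $\delta\le\ell_0$. Then
\begin{equation}\label{eq:Z}
\cJ(\tilde\nu)\le\cZ\le c'\lambda^{1-1/n}.
\end{equation}

If $r(x)>r_1(x)$, the supremum defining $r(x)$ is attained at some pair $(y,\ell)$. Then $x\in B(y,\ell/\tau)$, and $r(y)=\ell$ because $r$ is $\tau$-Lipschitz. For such pairs,
\[\nu(B(y,5\ell/\tau))\le c'\lambda\ell^{n-1},\qquad\int_{B(y,6\ell)}r\tilde\nu^2\gtrsim\lambda^2\ell^{n-1}.\]
Vitali's covering lemma, \eqref{eq:bd} and \eqref{eq:Z} give $\nu(\{r>r_1\})\le c'\lambda^{-1/n}$. Recalling \eqref{eq:pol}, we fix $\lambda$ and then $\delta$ so that $\nu(\{r>\tau\rho\})\le2\ep$.

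\emph{Step 5. Conclusion.} Let $y\in E$ with $r(y)=\tau\rho(y)$. By \eqref{eq:sigma}, the function $K_*(\mathbf 1_{B_{10}}\mu)$ exceeds $\Lambda_0/2-c$ on $B(y,4r(y))$. The regularisation spreads the mass at $y$ within this ball. Therefore
\[\nu(E)\le2\ep+\tilde\nu\big(\{K_*(\mathbf 1_{B_{10}}\mu)>\Lambda_0/2-c\}\big).\]
By \eqref{eq:Z}, we have $\int_0^\infty\beta_{\tilde\nu}(x,\ell)^2\frac{\mathrm d\ell}\ell\le c'\lambda/\ep$ outside a set of $\tilde\nu$-measure at most $\ep$. In view of \eqref{eq:dens}, Lemma~\ref{lem:CZ} applies to the restriction of $\tilde\nu$ to the complement of this set. Since $|\mu|(B_{10})\ls1$, a large $\Lambda_0$ gives \eqref{eq:red}.
\end{proof}

\section{Codimension $s=1$: Proofs of Theorems~\ref{thm:main} and~\ref{thm:K}}\label{sec:proof}
\begin{proof}[Proof of Theorem~\ref{thm:K}]
By duality, truncation and mollification of $\mu$, it suffices to prove $|\int f\cdot\sigma|\le c\|f\|_1$ for $\sigma$ as in Section~\ref{sec:flat}. We shall choose $\ep>0$, then $\delta\in(0,\frac1{10})$, and then $\Lambda$.

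\emph{Step 1. Stopping scales.} Let $r_0$ be a constant so large that $|\sigma^{r_0}|\le1$. Given a $\frac1{10}$-Lipschitz function $r_i\ge0$, put $\sigma_i(x)=\sigma^{r_i(x)}(x)$ and
\[\rho_{i+1}(x)=\sup\big\{(\ell-|x-y|)_+:\ 0<\ell\le r_i(y),\ |\sigma^\ell(y)-\sigma_i(y)|\ge\Lambda\big\},\qquad r_{i+1}=\delta\rho_{i+1},\]
where $\sup\emptyset=0$. By \eqref{eq:sigma}, for large $\Lambda$ the pairs in the supremum have $\ell\le r_i(y)/100$. So $\rho_{i+1}\le r_i/50$. Since $\sigma$ is Lipschitz, $r_i\equiv0$ for all large $i$. Let $\Omega_i=\{r_i>0\}$. The definition and \eqref{eq:sigma} give two properties:
\begin{enumerate}
\item $|\sigma_{i+1}-\sigma_i|\le c(\Lambda,\delta)$ on $\R^n$;
\item for each $x\in\Omega_{i+1}$ there is $\ell\in[\rho_{i+1}(x),r_i(x)/20]$ with $|\sigma^\ell(x)-\sigma_i(x)|\ge\Lambda-c$.
\end{enumerate}

\emph{Step 2. Successive averages.} Let $T_ih=\int\phi_{r_i(y)}(\cdot-y)h(y)\dd y$, with $\phi_0$ the Dirac mass. This operator is positive, preserves integrals, and satisfies $T_i^*\sigma=\sigma_i$. For $j\geq i$, the operator $T_j$ keeps mass in $\Omega_i$ inside $\Omega_i$, and acts as the identity outside. Put $f_i=f$ for large $i$, and $f_i=T_if_{i+1}$ in general. Define
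\[m_i=\int_{\Omega_i}|f_{i+1}|,\qquad d_i=\int\big(T_i|f_{i+1}|-|f_i|\big)=\|f_{i+1}\|_1-\|f_i\|_1\ge0.\]
Then $\sum_id_i\le\|f\|_1$ and $m_0\le\|f\|_1$. We have $|\int f_0\cdot\sigma|=|\int f_1\cdot\sigma_0|\le\|f\|_1$, and
\[\int(f_{i+1}-f_i)\cdot\sigma=\int_{\Omega_i}f_{i+2}\cdot(\sigma_{i+1}-T_{i+1}^*\sigma_i).\]
By (a) and \eqref{eq:sigma}, the last integral is at most $c(\Lambda,\delta)(m_i+d_{i+1})$ in modulus. It therefore remains to prove that
\begin{equation}\label{eq:pack}
\sum_im_i\le c\|f\|_1 .
\end{equation}

\emph{Step 3. The packing estimate.} Write $\phi_0-\phi=\di\Phi$, with $\Phi$ integrable and supported in $\overline{B_1}$. Summing the differences $f_{j+1}-T_jf_{j+1}$ over $j>i$ gives $f=f_{i+1}+\di G$, where
\[G=\sum_{j>i}\int_{\Omega_j}f_{j+1}(y)\otimes r_j(y)\Phi_{r_j(y)}(\cdot-y)\dd y,\qquad\int\frac{|G|}{\rho_{i+1}}\ls\delta\sum_{j>i}2^{i-j}m_j .\]
For $z\in\Omega_i$ let $R=r_i(z)/4$ and $B=B(z,R)$. Apply Proposition~\ref{prop:core} on $B$, with $F=f_{i+1}$ and $\rho=\min(\rho_{i+1},R)$. If $\Lambda\ge\Lambda_0+c$, then (b) shows that $E\supset\Omega_{i+1}\cap B(z,R/2)$. Moreover, $\phi_{r_i(y)}(z-y)\gtrsim R^{-n}$ for $y\in B$, so the triangle inequality gives
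\[R^{-n}\Big(\int_B|F|-\Big|\int_BF\Big|\Big)\ls T_i|F|(z)-|T_iF|(z).\]
Multiply the estimate of Proposition~\ref{prop:core} by $R^{-n}$ and integrate over $z\in\Omega_i$. Since $r_i$ is $\frac1{10}$-Lipschitz, we obtain
\[m_{i+1}-d_{i+1}=\int_{\Omega_{i+1}}|f_{i+1}|\le c\,\ep m_i+c\,c_\ep\Big(d_i+\delta\sum_{j>i}2^{i-j}m_j\Big),\]
with $c$ independent of $\ep$, $\delta$ and $\Lambda$. Sum over $i$; only finitely many terms are nonzero. Choosing $\ep$ small and then $\delta$ small yields \eqref{eq:pack}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (b) implies (c), and (c) implies (a) by \cite[Prop.~1.3]{GRV}. Assume (a). As in \cite{VS}, put
\[\LL[\xi]=\det(\A[\xi]^*\A[\xi])\,\mathrm{Id}-\A[\xi]\operatorname{adj}(\A[\xi]^*\A[\xi])\A[\xi]^*.\]
Then $\LL[D]\A[D]=0$, and $\ker\LL[\xi]=\im\A[\xi]$ for $\xi\ne0$. By \eqref{eq:SC}, the operator $\LL[D]$ satisfies the assumption of Theorem~\ref{thm:K}. For $|\alpha|=k-1$, the map $\A[D]u\mapsto\partial^\alpha u$ has the symbol $-\mathrm i\,\xi^\alpha(\A[\xi]^*\A[\xi])^{-1}\A[\xi]^*$. This symbol is odd, smooth away from $0$, and homogeneous of degree $-1$. Since $n\ge2$, the map is convolution with an odd kernel. Theorem~\ref{thm:K}, applied to each component, gives (b).
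\end{proof}

\section{Function Space Implications}\label{sec:BV}
\begin{proof}[Proof of Theorem~\ref{thm:BV}]
Let $v=D^{k-1}u$. For (a), we may assume that $\mu$ is finite. It suffices to bound $\int\fint_{B(x,r(x))}|v|\dd y\dd\mu(x)$, uniformly over Borel functions $r$ that are bounded away from zero. This integral equals $\int|v|\dd\mu'$ for a measure $\mu'$ with bounded density. Grouping the points $x$ according to the size of $r(x)$ shows that
\[\mu'(B(y,R))\ls\sum_{j\ge0}2^{-jn}\mu(B(y,2^{j+1}R))\ls\|\mu\|_{\Le^{1,n-1}}R^{n-1}.\]
By cutting off and mollifying, choose $u_j\in\Cc$ with $u_j\to u$ in $\mathrm W^{k-1,1}$ and $\|\A[D]u_j\|_1\to|\A[D]u|(\R^n)$. Now apply Theorem~\ref{thm:main} to $u_j$ and $\mu'$.

If (b) fails, Frostman's lemma gives a nonzero measure $\mu$ with $\|\mu\|_{\Le^{1,n-1}}\le1$ and compact support in $E\cap S_v$. The function
\[o(x)=\limsup_{r,r'\to0}\fint_{B(x,r)}\fint_{B(x,r')}|v(y)-v(z)|\dd y\dd z\]
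is positive on $S_v$. Given $\delta>0$, choose $\chi\in\Cc(\R^n,[0,1])$ equal to $1$ near $\spt\mu$, with $\int\chi\dd|\A[D]u|\le\delta$. Let $u^t=\chi(u-\phi_t*u)$. Then $o\le2\mathcal M(D^{k-1}u^t)$ on $\spt\mu$, and $\limsup_{t\to0}|\A[D]u^t|(\R^n)\le2\delta$. By (a), $\int o\dd\mu\ls\delta$. Since $\delta$ is arbitrary, this is a contradiction.

Finally, the symmetric gradient $\mathrm E$ is elliptic and strongly cancelling \cite[Sec.~3]{GRV}. For $u\in\mathrm{BD}(\R^n)$, \textsc{Ambrosio, Coscia} and \textsc{Dal Maso} \cite{ACD} proved that $|\mathrm Eu|(S_u\setminus J_u)=0$. Applying (b) to the Borel set $S_u\setminus J_u$ gives $\HH(S_u\setminus J_u)=0$. The local statement follows on multiplying by cut-off functions.
\end{proof}

\end{document}
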